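\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{cucu}{Cuculescu's construction \cite{Cu}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Dy}{\mathscr{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Var}{\mathsf{Var}}

\begin{document}

\title[Operator-valued variation and jump inequalities]{Operator-valued variation and jump inequalities beyond doubling measures}
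\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove L\'epingle's inequality for martingales in an arbitrary semifinite von Neumann algebra. The endpoint jump inequality holds in $L_2$ and in weak type $(1,1)$. The $\rho$-variation is bounded on $L_p$ when $\rho>\max\{2,p'\}$, and this threshold cannot be lowered. We deduce weak type $(1,1)$ variation estimates for operator-valued Haar shifts over arbitrary Borel measures, for sharply truncated singular integrals and for ergodic averages. Stopping times are replaced by reflection in a ball of the operator norm.
\end{abstract}
\maketitle

\section{Introduction}

Let $x=(x_t)_{t\in I}$ be a family of numbers indexed by a totally ordered set. A \emph{chain} $t_1<\dots<t_m$ in $I$ determines the increments
\[
\Delta_1x=x_{t_1},\qquad \Delta_ix=x_{t_i}-x_{t_{i-1}}\quad(i\ge2).
\]
The \emph{$\rho$-variation} of $x$ is the supremum of $(\sum_i|\Delta_ix|^\rho)^{1/\rho}$ over all chains. The \emph{jump count} $N_\delta(x)$ is the largest number of increments of a chain that exceed $\delta$ in modulus. L\'epingle \cite{Le} proved that the $\rho$-variation of a martingale is bounded on $L_p$ for $\rho>2$. This fails for $\rho=2$ \cite{Qi}, where the substitute is a bound for $\delta N_\delta^{1/2}$, uniform in $\delta$ \cite{PX1,Bo}. The same estimates hold for ergodic averages \cite{Bo,JKRW} and truncated singular integrals \cite{CJRW,JSW}. They contain the corresponding maximal inequalities, and they give a quantitative form of almost everywhere convergence.

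Maximal and weak type inequalities have by now a satisfactory noncommutative theory. See \cite{Cu,Ju} for martingales, \cite{JX,Me,HLW} for averages, and \cite{Pa,CCP,HLaX,HWWX} for singular integrals. For Haar shifts over arbitrary measures, Conde-Alonso and L\'opez-S\'anchez \cite{CL} extended the weak type theorem of \cite{LMP} to operator-valued functions. Variation has lagged behind. The results of \cite{HX,HLiX,LWXZ} control square functions or differential transforms along a \emph{fixed} sequence of times. To our knowledge, no estimate with the supremum over all chains inside the norm was known, even for matrix-valued dyadic martingales. The classical proof stops the martingale each time it has moved by $\delta$. A matrix-valued martingale moves in different directions at different times, and no scalar stopping time records this. In this paper we prove the noncommutative jump and variation inequalities by a different method.

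Let $(\A,\tau)$ be a von Neumann algebra with a normal semifinite faithful trace, and write $\|\cdot\|_p$ for the norm of $L_p(\A)$; see \cite{PX2}. The model case is $\A=L_\infty(\R^d,\mu)\overline{\otimes}\M$ with $\tau=\int\nu\,d\mu$, where $(\M,\nu)$ is another such algebra. If $\M$ is a matrix algebra, the point is that no constant depends on its size. A \emph{path} is a family $x=(x_t)_{t\in I}$ of $\tau$-measurable operators. We set
\begin{gather*}
\Var(x)=\sup_{\text{chains}}\sum_i\|\Delta_ix\|_1,\qquad
\TV_\delta(x)=\inf\Big\{\Var(x-z):\ \sup_t\|z_t\|_\infty\le\delta\Big\},\\
\J(x)=\sup_{\delta>0}\big(\delta\,\TV_\delta(x)\big)^{1/2}.
\end{gather*}
Thus $\TV_\delta(x)$ is the least total movement, measured by the trace, needed to follow $x$ within distance $\delta$. For commutative $\A$ one has $\J(x)\approx\sup_\delta\|\delta N_\delta(x)^{1/2}\|_2$. This is the description of jumps by real interpolation from \cite{PX1,MSZ}.

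To define the $\rho$-variation we give $\ell_\rho$ its natural operator space structure \cite{Pi} and put
\[
\V_\rho(x)=\sup_{\text{chains}}\big\|(\Delta_ix)_i\big\|_{\A\otimes_{\min}\ell_\rho},\qquad
\|x\|_{L_p(\A;\V_\rho)}=\inf_{x_t=ay_tb}\|a\|_{2p}\,\V_\rho(y)\,\|b\|_{2p}.
\]
For matrices, \cite[Chapter 1]{Pi} gives the explicit formula
\begin{equation}\label{eq:min}
\|(w_i)\|_{M_n\otimes_{\min}\ell_\rho}=\sup\Big\{\Big(\sum_i\|\alpha w_i\beta\|_\rho^\rho\Big)^{1/\rho}:\ \|\alpha\|_{2\rho},\|\beta\|_{2\rho}\le1\Big\}.
\end{equation}
For commutative $\A$, the quantity $\|x\|_{L_p(\A;\V_\rho)}$ is the $L_p$ norm of the pointwise $\rho$-variation. In general it dominates the maximal norm of \cite{Ju}. Moreover, $\V_\rho(x)$ dominates the $\rho$-variation of $(\varphi(x_t))_t$ for every state $\varphi$.

We say that a linear map $f\mapsto x(f)$, from operators to paths, \emph{satisfies the jump inequalities} if there is a constant $C$ such that:
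\begin{enumerate}[(J1)]
\item For $f\in L_1(\A)$ and $\lambda>0$ there is a projection $e\in\A$ with
\[
\tau(1-e)\le C\lambda^{-1}\|f\|_1,\qquad \J\big(e\,x(f)\,e\big)^2\le C\lambda\|f\|_1 .
\]
\item For $f\in L_2(\A)$ we have $\J(x(f))\le C\|f\|_2$.
\end{enumerate}
In the commutative case (J1) implies $\sup_\delta\|\delta N_\delta^{1/2}\|_{1,\infty}\lesssim\|f\|_1$. By Lemma \ref{lem:var} below, (J1) also implies the \emph{weak type $(1,1)$ variation inequality}: for $\rho>2$, $f\in L_1(\A)$ and $\lambda>0$ there is a projection $e$ with
\begin{equation}\label{eq:weakV}
\tau(1-e)\le C_\rho\lambda^{-1}\|f\|_1,\qquad \V_\rho\big(e\,x(f)\,e\big)\le C_\rho\lambda .
\end{equation}
A single projection serves all chains.

Let $(\A_n)_{n\ge1}$ be any filtration of $\A$ with trace preserving conditional expectations $\E_n$. Write $f_n=\E_nf$, $f_0=0$ and $df_n=\D_nf=f_n-f_{n-1}$. No regularity of the filtration is assumed.

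\begin{theo}\label{thm:A}
The following hold, with constants independent of $\A$ and of the filtration.
\begin{enumerate}[\normalfont(a)]
\item The map $f\mapsto(f_n)_{n\ge1}$ satisfies the jump inequalities. In particular it satisfies \eqref{eq:weakV} for every $\rho>2$.
\item If $1<p<\infty$, $p'=p/(p-1)$ and $\rho>\max\{2,p'\}$, then
\[
\big\|(f_n)_{n\ge1}\big\|_{L_p(\A;\V_\rho)}\le C_{p,\rho}\|f\|_p .
\]
\end{enumerate}
No uniform estimate as in {\normalfont(b)} holds if $\rho\le2$ or $\rho<p'$.
\end{theo}

The restriction involving $p'$ has no commutative counterpart. For $1<p<2$ and $2<\rho<p'$ the strong inequality fails, although the weak type $(1,1)$ inequality holds.

We turn to the operators of \cite{CL}. Let $\mu$ be a locally finite Borel measure on $\R^d$ and $\A=L_\infty(\mu)\overline\otimes\M$. Let $\Dy_k$ be the dyadic cubes of side $2^{-k}$, and $\Dy_k(Q)$ the $k$-th descendants of $Q$. By a cancellative Haar system we mean a family $\{\phi_Q\}$ in which $\phi_Q$ is supported in $Q$, is constant on the children of $Q$, has $\mu$-integral zero and satisfies $\|\phi_Q\|_2\le1$. Take two such systems $\{\phi_Q\}$ and $\{\psi_Q\}$, integers $r,s\ge0$, and uniformly bounded symbols $\alpha^Q_{R,S}$ in the center of $\M$. Define
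\[
\mathsf S_kf=\sum_{Q\in\Dy_k}\ \sum_{R\in\Dy_r(Q),\,S\in\Dy_s(Q)}\alpha^Q_{R,S}\Big(\int f\phi_R\,d\mu\Big)\psi_S .
\]
The Haar shift is $\sum_k\mathsf S_k$. Let $\Xi$ be the supremum of $\|\phi_R\|_\infty\|\psi_S\|_1$ over the pairs $R,S$ appearing in these sums. For nondegenerate symbols, $\Xi<\infty$ is already necessary for the weak type $(1,1)$ of the shift \cite{LMP,CL}. It turns out to give much more.

\begin{theo}\label{thm:B}
If $\Xi<\infty$, the truncated shifts $f\mapsto\big(\sum_{k=1}^n\mathsf S_kf\big)_{n\ge1}$ satisfy the jump inequalities. The constant depends only on $d$, $r$, $s$, $\Xi$ and the bound of the symbols.
\end{theo}

The choice of the first generation is only a normalization. Our third result concerns Lebesgue measure. Let $K\in C^1(\R^d\setminus\{0\})$ satisfy
\[
|K(z)|\le|z|^{-d},\qquad|\nabla K(z)|\le|z|^{-d-1},\qquad\int_{a<|z|<b}K(z)\,dz=0\quad(0<a<b).
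\]
Up to a constant, this covers the Hilbert, Riesz and Beurling transforms. Let $B_t$ be the ball of radius $t$ centered at the origin, and put
\[
T_tf(x)=\int_{|z|>t}K(z)f(x-z)\,dz,\qquad M_tf(x)=\frac1{|B_t|}\int_{B_t}f(x-z)\,dz .
\]
On $L_1$, the operator $T_t$ is understood as the continuous extension from simple functions, with values in $L_{1,\infty}$.

\begin{theo}\label{thm:C}
Let $\A=L_\infty(\R^d)\overline\otimes\M$. The maps $f\mapsto(T_tf)_{t>0}$ and $f\mapsto(M_tf)_{t>0}$ satisfy the jump inequalities, with constants depending only on $d$.
\end{theo}

\begin{coro}\label{cor:D}
Let $\M$ have separable predual, and let $\alpha$ be a weak-$*$ continuous action of $\R^d$ on $\M$ by trace preserving automorphisms. The ergodic averages $A_tf=|B_t|^{-1}\int_{B_t}\alpha_z(f)\,dz$, $t>0$, satisfy {\normalfont(J2)}, and they satisfy \eqref{eq:weakV} for every $\rho>2$.
\end{coro}

All these results rest on Proposition \ref{prop:refl}. Instead of stopping a martingale, we let it run and project it back onto a ball of the operator norm after each step. The parts that are cut off form a path of bounded variation in $L_1$. For scalar paths this is the play operator, or two-sided Skorokhod reflection, whose relation to $\TV_\delta$ is studied in \cite{LG}. The same proposition applies to an increasing family of projections. This second use handles the sharp truncations in Theorem \ref{thm:C}.

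\section{The reflection decomposition}

We use three standard properties of the norms of $\A\otimes_{\min}\ell_\rho$ \cite{Pi}.
\begin{enumerate}[(N1)]
\item The norm of $(w_i)$ is $\max_i\|w_i\|_\infty$ for $\rho=\infty$. It is $\|\sum_iw_i\|_\infty$ for $\rho=1$ if all $w_i\ge0$.
\item Each norm is weak-$*$ lower semicontinuous. It satisfies Ruan's axioms, so $\V_\rho(\sum_jc_j^*y^jc_j)\le\sup_j\V_\rho(y^j)$ whenever $\sum_jc_j^*c_j\le1$.
\item The three lines lemma holds for the scale $(\A\otimes_{\min}\ell_\rho)_\rho$. In particular $\V_\rho\le\V_1^{1/\rho}\,\V_\infty^{1-1/\rho}$.
\end{enumerate}
For $a\ge0$ we write $x\prec_\rho a$ if $x_t=a^{1/2}y_ta^{1/2}$ with $\V_\rho(y)\le1$. In that case $\|x\|_{L_p(\A;\V_\rho)}\le\|a\|_p$. Suppose that $x^j\prec_\rho a_j$ and that $a=\sum_ja_j$ converges in some $L_p$. Writing $a_j^{1/2}=c_ja^{1/2}$ with $\sum_jc_j^*c_j\le1$, we get from (N2) that
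\begin{equation}\label{eq:add}
\sum_jx^j\prec_\rho\sum_ja_j .
\end{equation}
By (N1), an increasing path with $0\le y_t\le a$ satisfies $y\prec_1a$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[\normalfont(a)]
\item $\TV_\delta(x)$ is the supremum of $\TV_\delta(x|_F)$ over the finite sets $F\subset I$.
\item $\J(x^*)=\J(x)$ and $\J(axb)\le\|a\|_\infty\J(x)\|b\|_\infty$. If $\sum_jx^j_t$ converges in measure for each $t$, then $\J(\sum_jx^j)\le\sum_j\J(x^j)$.
\item If $I$ is a disjoint union of intervals $I_k$, then $\J(x)^2\le2\sum_k\J(x|_{I_k})^2$. Reversing the order of $I$, or multiplying $x$ by a monotone function with values in $[0,1]$, at most doubles $\J(x)^2$.
\item If $\Var(y)<\infty$, then $y\prec_1a$ for some $a\ge0$ with $\tau(a)\le2\Var(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a nearly optimal $z^F$ for each finite $F$, and let $z_t$ be a weak-$*$ limit of $z^F_t$ as $F$ increases. The $L_1$ norm of an increment is computed by testing against contractions in $L_1\cap\A$. It is therefore lower semicontinuous along this limit.

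(b) Only the triangle inequality needs an argument. Put $\Sigma=\sum_j\J(x^j)$ and $\delta_j=\delta\J(x^j)/\Sigma$. Adding the approximants gives
\[
\TV_\delta\Big(\sum_jx^j\Big)\le\sum_j\TV_{\delta_j}(x^j)\le\sum_j\J(x^j)^2/\delta_j=\Sigma^2/\delta .
\]

(c) All three claims follow from $\sup_t\|y_t\|_1\le\Var(y)$.

(d) Suppose that $y$ is self-adjoint and $I$ is finite. Let $y^\pm_t$ be the sum of the positive or negative parts of the increments up to time $t$. Then $y=y^+-y^-$, the paths $y^\pm$ increase, and $\tau(y^+_t+y^-_t)\le\Var(y)$. For general $I$, take weak-$*$ limits in $\A^*$ over finite subsets and pass to normal parts. This preserves the three relations. Now apply \eqref{eq:add} to the real and imaginary parts of $y$.
\end{proof}

\begin{lemma}\label{lem:var}
Let $\lambda,m>0$.
\begin{enumerate}[\normalfont(a)]
\item If $\Var(y)\le m$, there is a projection $e$ with $\tau(1-e)\le2m/\lambda$ and $\J(eye)^2\le\lambda m$.
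\item If $\J(x)^2\le\lambda m$ and $\rho>2$, there is a projection $e$ with $\tau(1-e)\le C_\rho m/\lambda$ and $\V_\rho(exe)\le C_\rho\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $a$ from Lemma \ref{lem:basic}(d) and put $e=1_{[0,\lambda]}(a)$. Then $\|ey_te\|_\infty\le\lambda$ for all $t$. So $\TV_\delta(eye)$ vanishes for $\delta\ge\lambda$, and it is always at most $m$.

(b) For $k\ge0$ choose $y^k$ with $\sup_t\|x_t-y^k_t\|_\infty\le2^{-k}\lambda$ and $\Var(y^k)\le2^{k+1}m$. Then $y^k\prec_1a_k$ with $\tau(a_k)\le2^{k+2}m$. Put
\[
\eta=\frac{\rho-2}2,\qquad a=\sum_k2^{-k(1+\eta)}a_k,\qquad e=1_{[0,\lambda]}(a).
\]
We have $\tau(1-e)\le C_\rho m/\lambda$ and $\V_1(ey^ke)\le2^{k(1+\eta)}\lambda$. Also $\V_\infty(y^{k+1}-y^k)\le3\cdot2^{-k}\lambda$. Hence (N3) gives
\[
\V_\rho\big(e(y^{k+1}-y^k)e\big)\le C_\rho\,2^{-k\eta/\rho}\lambda .
\]
It remains to sum the series $x=y^0+\sum_k(y^{k+1}-y^k)$.
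\end{proof}

\begin{remark}\label{rem:dense}
Property (J1) passes to finite linear combinations, by intersecting the projections. It also passes to series $f=\sum_if^i$ with $\|f^i\|_1\lesssim4^{-i}\|f\|_1$. Indeed, apply it to $f^i$ at height $2^{-i}\lambda$, intersect the projections and use Lemma \ref{lem:basic}(b). The same is true of \eqref{eq:weakV}. So we may take $f$ positive, and in any convenient dense class.
\end{remark}

For $w\in L_2(\A)$ with polar decomposition $w=u|w|$, let $[w]_\delta=u\min\{|w|,\delta\}$.

\begin{prop}\label{prop:refl}
Let $\{0\}=H_0\subset H_1\subset\cdots$ be subspaces of $L_2(\A)$ that are stable under $w\mapsto[w]_\delta$. Let $x_n=d_1+\dots+d_n$, where $d_n\in H_n$ and $d_n\perp H_{n-1}$. Define
\begin{equation}\label{eq:refl}
z_0=0,\qquad w_n=z_{n-1}+d_n,\qquad z_n=[w_n]_\delta .
\end{equation}
Then $\|z_n\|_\infty\le\delta$ and $2\delta\,\Var(x-z)\le\sum_n\|d_n\|_2^2$.
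\end{prop}

\begin{proof}
The $n$-th increment of $x-z$ is $w_n-z_n$. By functional calculus,
\begin{equation}\label{eq:ito}
2\delta\,|w_n-z_n|\le|w_n|^2-|z_n|^2 .
\end{equation}
By induction $z_{n-1}\in H_{n-1}$, so $\|w_n\|_2^2=\|z_{n-1}\|_2^2+\|d_n\|_2^2$. Take the trace in \eqref{eq:ito} and add.
\end{proof}

There are two cases of interest. Taking $H_n=L_2(\A_n)$, we find that every martingale satisfies
\begin{equation}\label{eq:mart}
\J(x)\le\sup_n\|x_n\|_2 .
\end{equation}
Next, let $(P_t)$ be increasing projections, $U\in L_2(\A)$ and $V\in\A$. Along any chain, take $H_n=L_2(\A)P_{t_n}$. With Lemma \ref{lem:basic}(a) and (b), this gives
\begin{equation}\label{eq:nest}
\J\big((UP_tV)_t\big)\le\|U\|_2\|V\|_\infty .
\end{equation}

\section{Martingales and Haar shift operators}

\begin{cucu}
Let $f\in L_p(\A)$ be positive, $1\le p<\infty$, and let $\lambda>0$. There are decreasing projections $q_n\in\A_n$, with $q_0=1$, such that $q_n$ commutes with $q_{n-1}f_nq_{n-1}$ and, for $p_n=q_{n-1}-q_n$,
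\[
q_nf_nq_n\le\lambda q_n,\qquad p_nf_np_n\ge\lambda p_n .
\]
Consequently $\lambda\tau(p_n)\le\tau(p_nf)$, and $q=\bigwedge_nq_n$ satisfies $\tau(1-q)\le\lambda^{-p}\|f\|_p^p$.
\end{cucu}

Fix $f\in L_1(\A)$ positive and $\lambda>0$. Put $y_n=q_nf_nq_n$ and $u_n=\E_{n-1}(p_nf_np_n)$. By the commutation property, $\E_{n-1}y_n=y_{n-1}-u_n$ for $n\ge2$. Hence
\begin{equation}\label{eq:gundy}
g_n=y_n+\sum_{i=2}^nu_i
\end{equation}
is a martingale, and $\sum_i\|u_i\|_1\le\|f\|_1$. Part (a) of the next lemma goes back to \cite{Ra,PR}.

\begin{lemma}\label{lem:cucu}
\begin{enumerate}[\normalfont(a)]
\item $\|g_n\|_2^2\le2\lambda\|f\|_1$ for all $n$.
\item $\|q_kf_nq_k-y_n\|_1\le3\,\tau((q_k-q_n)f)$ for $k\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $0\le y_{i-1}\le\lambda$, for $i\ge2$ we have
\[
\|dg_i\|_2^2=\|y_i\|_2^2-\|y_{i-1}-u_i\|_2^2\le\|y_i\|_2^2-\|y_{i-1}\|_2^2+2\lambda\tau(p_if).
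\]
Add these, and use $\|y_n\|_2^2\le\lambda\tau(q_nf)$.

(b) With $P=q_k-q_n$, the difference is $Pf_nP+Pf_nq_n+q_nf_nP$. The first term has norm $\tau(Pf)$. Since $\lambda\tau(P)\le\tau(Pf)$,
\[
\|Pf_nq_n\|_1\le\|P\|_2\,\|Pf_n^{1/2}\|_2\,\|f_n^{1/2}q_n\|_\infty\le\big(\tau(P)\,\tau(Pf)\,\lambda\big)^{1/2}\le\tau(Pf).\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem \ref{thm:A}(a)}
Property (J2) is \eqref{eq:mart}. For (J1), let $f\ge0$. By \eqref{eq:gundy},
\[
qf_nq=qg_nq-q\Big(\sum_{i=2}^nu_i\Big)q .
\]
The first path has $\J^2\le2\lambda\|f\|_1$, by \eqref{eq:mart} and Lemma \ref{lem:cucu}(a). The second has $\Var\le\|f\|_1$. Let $e'$ be the projection that Lemma \ref{lem:var}(a) assigns to the second path, and take $e=q\wedge e'$. \qed

\subsection*{Proof of Theorem \ref{thm:B}}
We use the dyadic filtration and write $j=k+r+1$. The cancellation of the Haar systems gives $\mathsf S_k=\D_{k+s+1}\mathsf S_k\D_j$. Since the symbols are central, $\mathsf S_k$ is an $\A_k$-bimodule map. With $\kappa=\sup\|\alpha^Q_{R,S}\|_\infty$, the triangle inequality and orthogonality give
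\[
\|\mathsf S_k\|_{L_1\to L_1}\le2^{sd}\kappa\,\Xi,\qquad\|\mathsf S_k\|_{L_2\to L_2}\le2^{(r+s)d/2}\kappa .
\]
So for $f\in L_2$ the truncated shifts form a martingale with $L_2$ norm $\lesssim\|f\|_2$. Thus (J2) follows from \eqref{eq:mart}.

For (J1), let $f\ge0$. Since $y_j-y_{j-1}=dg_j-u_j$, we have $q_k\,df_j\,q_k=dg_j+\beta_k$, where
\[
\beta_k=(q_kf_jq_k-y_j)-(q_kf_{j-1}q_k-y_{j-1})-u_j .
\]
Lemma \ref{lem:cucu}(b) gives $\sum_k\|\beta_k\|_1\le(6r+4)\|f\|_1$. As $q\le q_k\in\A_k$,
\[
q\,\mathsf S_k(f)\,q=q\,\mathsf S_k(q_k\,df_j\,q_k)\,q=q\,\mathsf S_k(dg_j)\,q+q\,\mathsf S_k(\beta_k)\,q .
\]
The partial sums of $\mathsf S_k(dg_j)$ form a martingale whose squared $L_2$ norm is $\lesssim\lambda\|f\|_1$. The partial sums of $\mathsf S_k(\beta_k)$ have $\Var\lesssim\|f\|_1$. We conclude as in the previous proof. \qed

\medskip
The strong inequality needs two more lemmas. The first is a form of the Garsia--Neveu lemma. Its proof uses a majorant built from Cuculescu's projections at dyadic heights, as in \cite{JX,CR}.

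\begin{lemma}\label{lem:garsia}
Let $a_n\in\A_n$ be positive, and suppose that $\E_k\sum_{n\ge k}a_n\le c$ for all $k$. Then $a=\sum_na_n$ satisfies $\|a\|_s\le C_s\,c^{1-1/s}\|a\|_1^{1/s}$ for $1\le s<\infty$.
\end{lemma}

\begin{proof}
Let $s>1$, let $b\ge0$ with $\|b\|_{s'}=1$, and let $t>0$. For $i\ge0$, let $q_n^i$ be the Cuculescu projections of $b$ at height $2^it$. Put $e_n^j=\bigwedge_{i\ge j}q^i_n$. These projections decrease in $n$, increase to $1$ in $j$, and satisfy $\tau(1-e^j_n)\le C_s(2^jt)^{-s'}$.

Fix $n$ and set $\pi_0=e^0_n$ and $\pi_j=e^j_n-e_n^{j-1}$ for $j\ge1$. Then $\pi_jb_n\pi_j\le2^jt\,\pi_j$. By the Cauchy--Schwarz inequality,
\[
b_n\le2\sum_{j\ge0}(j+1)^2\pi_jb_n\pi_j\le2t+W_n,\qquad W_n=2t\sum_{j\ge1}(j+1)^22^j(1-e_n^{j-1}).
\]
The sequence $(W_n)$ is adapted and increasing, and $\tau(W_n)\le C_st^{1-s'}$. With $W_0=0$ we get
\begin{align*}
\tau(ba)=\sum_n\tau(b_na_n)&\le2t\|a\|_1+\sum_k\tau\Big((W_k-W_{k-1})\,\E_k\sum_{n\ge k}a_n\Big)\\
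&\le2t\|a\|_1+C_s\,c\,t^{1-s'} .
\end{align*}
Choose $t^{s'}=c/\|a\|_1$.
\end{proof}

In the second lemma, $a$ is the weighted geometric mean of $a_0$ and $a_1$. What matters is that it does not depend on the exponents $p_0,p_1$.

\begin{lemma}\label{lem:mean}
Let $x\prec_{\rho_0}a_0$ and $x\prec_{\rho_1}a_1$. Let $0<\theta<1$ and $\frac1\rho=\frac{1-\theta}{\rho_0}+\frac\theta{\rho_1}$. There is $a\ge0$ such that $x\prec_\rho a$ and
\[
\|a\|_p\le\|a_0\|_{p_0}^{1-\theta}\|a_1\|_{p_1}^\theta\quad\text{whenever } 1\le p_0,p_1\le\infty\text{ and }\ \frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}.
\]
\end{lemma}

\begin{proof}
Put $w=(a_0+a_1)^{1/2}$ and work on the support of $w$. There is $0\le h\le1$ with $a_0=whw$ and $a_1=w(1-h)w$. By polar decomposition, $x_t=w\xi_tw$, where
\[
\xi_t=h^{1/2}y^0_th^{1/2}=(1-h)^{1/2}y^1_t(1-h)^{1/2},\qquad\V_{\rho_i}(y^i)\le1 .
\]
Let $P_n=1_{[1/n,1-1/n]}(h)$, and consider the entire function
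\[
G_n(\zeta)=P_nh^{(1-\zeta)/2}(1-h)^{\zeta/2},
\]
which is invertible in $P_n\A P_n$. On the line $\operatorname{Re}\zeta=i$, for $i=0,1$, the path $G_n(\zeta)^{-1}\xi G_n(\zeta)^{-1}$ has $\V_{\rho_i}\le1$. By (N3), its value at $\zeta=\theta$ has $\V_\rho\le1$. Pass to a weak-$*$ limit in $n$. Since $\xi$ is supported on both sides by $1_{(0,1)}(h)$, we obtain $\xi=GyG$ with $\V_\rho(y)\le1$ and $G=h^{(1-\theta)/2}(1-h)^{\theta/2}$. Thus $x\prec_\rho a$ for $a=|Gw|^2$.

Finally, $\|G_n(\zeta)w\|_{2p_i}\le\|a_i\|_{p_i}^{1/2}$ on the line $\operatorname{Re}\zeta=i$. Complex interpolation of the $L_p$ spaces and monotone convergence give the bound for $a$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:A}(b)}
Fix $\sigma\in(2,\rho)$ with $(\sigma-1)p'<\rho$. In the first three steps we assume that $0\le f\le1$ and $\|f\|_1\le m$.

\emph{Step 1.} Apply \eqref{eq:refl} to the martingale $(f_n)$, with $\delta\le1$. All the operators involved are self-adjoint. Put $a_n=|w_n-z_n|$. Then $a_n\le1$, because $\|df_n\|_\infty\le1$. For $n\ge2$ we have $\E_{n-1}w_n^2=z_{n-1}^2+\E_{n-1}df_n^2$. So \eqref{eq:ito} gives
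\[
2\delta\,\E_k\sum_{n>k}a_n\le z_k^2+\E_k\sum_{n>k}df_n^2\le2 .
\]
Hence $\E_k\sum_{n\ge k}a_n\le2/\delta$. Proposition \ref{prop:refl} gives $\sum_n\|a_n\|_1\le m/\delta$. Let $y^\delta=(f_n-z_n)_n$ and $a^\delta=\sum_na_n$. By Lemma \ref{lem:garsia},
\[
y^\delta\prec_1a^\delta,\qquad\|a^\delta\|_s\le C_s\,\delta^{-1}m^{1/s}\quad(1\le s<\infty).
\]

\emph{Step 2.} For $\delta=1$ nothing is cut off, so $y^1=0$. Therefore $(f_n)$ is the sum of the paths $y^{\delta/2}-y^\delta$ over $\delta=2^{-k}$, $k\ge0$. Each of them satisfies
\[
y^{\delta/2}-y^\delta\prec_\infty3\delta\cdot1,\qquad y^{\delta/2}-y^\delta\prec_1a^{\delta/2}+a^\delta .
\]
Lemma \ref{lem:mean} with $\theta=1/\sigma$ gives $y^{\delta/2}-y^\delta\prec_\sigma b^\delta$, where $\|b^\delta\|_s\le C_s\delta^{1-2/\sigma}m^{1/s}$ for all $\sigma\le s<\infty$. Since $\sigma>2$, we may sum using \eqref{eq:add}. We get a single operator $b$ with
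\[
(f_n)\prec_\sigma b,\qquad\|b\|_s\le C_{s,\sigma}\,m^{1/s}\quad(\sigma\le s<\infty).
\]

\emph{Step 3.} Let $\theta=\sigma/\rho$. The condition $(\sigma-1)p'<\rho$ says that $1/p<1-\theta+\theta/\sigma$. So there are $u\in(1,\infty)$ and $s\in(\sigma,\infty)$ with $1/p=(1-\theta)/u+\theta/s$. Junge's Doob inequality \cite{Ju} provides $b'$ such that $0\le f_n\le b'$ for all $n$ and $\|b'\|_u\le C_u\|f\|_u\le C_um^{1/u}$. In particular $(f_n)\prec_\infty b'$. Apply Lemma \ref{lem:mean} to $b'$ and $b$, and vary $s$ slightly. We find exponents $1<p_-<p<p_+$, independent of $f$, and one operator $a$ with
\begin{equation}\label{eq:layer}
(f_n)\prec_\rho a,\qquad\|a\|_{p_\pm}\lesssim m^{1/p_\pm}.
\end{equation}

\emph{Step 4.} Let $f\in L_p(\A)$ be positive; this suffices by \eqref{eq:add}. Let $c_k$ be its generalized singular value at $2^{k-1}$, so that $\sum_{k\in\Z}2^kc_k^p\lesssim\|f\|_p^p$. Write $f=\sum_kc_kf^k$, where $c_kf^k=f1_{(c_{k+1},c_k]}(f)$. Then $0\le f^k\le1$ and $\|f^k\|_1\le2^k$. Let $a_k$ be given by \eqref{eq:layer} for $f^k$, with $m=2^k$. We use the $J$-method for the real interpolation space $L_p=(L_{p_-},L_{p_+})_{\eta,p}$ \cite{PX2}, with parameters $2^{k(1/p_--1/p_+)}$. It gives
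\[
\Big\|\sum_kc_ka_k\Big\|_p\lesssim\Big(\sum_k2^kc_k^p\Big)^{1/p}\lesssim\|f\|_p .
\]
By \eqref{eq:add}, $(f_n)\prec_\rho\sum_kc_ka_k$. \qed

\subsection*{Sharpness of Theorem \ref{thm:A}(b)}
For $\rho\le2$ the estimate fails for scalar martingales \cite{Qi}. So let $2<\rho<p'$. Let $\A=M_{N+1}$, acting on a basis $v_0,\dots,v_N$, with matrix units $e_{ij}$. Let $\A_n$ be generated by the diagonal matrices and the $e_{ij}$ with $i,j\le n$. Take $f=\sum_{i=1}^Ne_{0i}$. Then $\|f\|_p=N^{1/2}$ and $df_i=e_{0i}$.

Suppose that $f_n=ay_nb$. After an arbitrarily small increase of their norms, $a$ and $b$ may be taken positive and invertible. The increments of $y$ are $(a^{-1}v_0)(b^{-1}v_i)^*$. In \eqref{eq:min}, let $\alpha$ be the projection onto $a^{-1}v_0$ and let $\beta=(N+1)^{-1/(2\rho)}$. This gives
\[
\V_\rho(y)\ge|a^{-1}v_0|\,(N+1)^{-\frac1{2\rho}}\Big(\sum_{i=1}^N|b^{-1}v_i|^\rho\Big)^{\frac1\rho}\gtrsim\|a\|_{2p}^{-1}\,N^{\frac1{2\rho}-\frac12}\,\|b^{-1}P\|_2 ,
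\]
where $P=1-e_{00}$. By H\"older's inequality, $N^{\frac12+\frac1{2p}}=\|P\|_{2p/(p+1)}\le\|b\|_{2p}\|b^{-1}P\|_2$. Therefore
\[
\|(f_n)\|_{L_p(\A;\V_\rho)}\gtrsim N^{\frac1{2\rho}+\frac1{2p}} .
\]
This is not $O(N^{1/2})$ when $\rho<p'$. \qed

\section{Singular integrals and averages}

Now $\A=L_\infty(\R^d)\overline\otimes\M$, and $(\E_k)_{k\in\Z}$ is the dyadic filtration for Lebesgue measure. As in the scalar theory \cite{JKRW,JSW}, we separate the variation inside each interval $I_k=(2^{-k-1},2^{-k}]$ from the variation along the dyadic radii. By Lemma \ref{lem:basic}(c), the orientation of the parameter is irrelevant.

We first restate \eqref{eq:nest} in integral form. Let $U,V$ be operator-valued functions on $\R^d\times\R^d$, and let $Y_t\subset\R^d\times\R^d$ be increasing measurable sets. Put
\[
F_t(x)=\int1_{Y_t}(x,y)\,U(x,y)V(x,y)\,dy .
\]
In the algebra $\A\overline\otimes B(\mathbb C\oplus L_2(dy))$, we can regard $U$ as a row, $V$ as a column and $1_{Y_t}$ as a projection $P_t$. Then $F_t=UP_tV$ lies in the corner $\A$. Hence
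\begin{equation}\label{eq:int}
\J(F)^2\le\iint\|U(x,y)\|_{L_2(\M)}^2\,dx\,dy\ \cdot\ \operatorname*{ess\,sup}_x\Big\|\int|V(x,y)|^2\,dy\Big\|_\M .
\end{equation}
The right side also bounds each $\|F_t\|_2^2$.

Let $\kappa_k$ be scalar functions on $\R^d$ with $|\kappa_k|\lesssim2^{kd}$ and $|\nabla\kappa_k|\lesssim2^{k(d+1)}$. For $t$ in the closure of $I_k$, set
\[
R_{k,t}h(x)=\int_{|x-y|\le t}\kappa_k(x-y)\big(h(y)-\E_kh(x)\big)\,dy ,
\]
and write $R_kh$ for the resulting path.

\begin{lemma}\label{lem:short}
\begin{enumerate}[\normalfont(a)]
\item Let $j\ge k$ and $h=u_1v_1+u_2v_2$, where $\E_jh=0$ and $\E_j(v_i^*v_i)\le1$. Then $\J(R_kh)\lesssim2^{(k-j)/2}(\|u_1\|_2+\|u_2\|_2)$.
\item Let $j\le k$ and $h\in L_2(\A_j)$. Then $\J(R_kh)\lesssim2^{(j-k)/2}\|h\|_2$.
\end{enumerate}
The same bounds hold for each $\|R_{k,t}h\|_2$.
\end{lemma}

\begin{proof}
(a) Here $\E_kh=0$. Put $H=\|u_1\|_2+\|u_2\|_2$. Let $\omega(x,y)$ be a scalar kernel with $|\omega|\le c$, supported where $x-y$ lies in a ball or a spherical shell. Suppose that the $\sqrt d\,2^{-j}$-neighborhood of this set has measure $v$. Apply \eqref{eq:int} with $U=|\omega|^{1/2}u_i(y)$ and $V=\omega|\omega|^{-1/2}v_i(y)$. We obtain
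\begin{equation}\label{eq:shell}
\J\Big(\Big(\int1_{Y_t}\,\omega(\cdot,y)h(y)\,dy\Big)_t\Big)\le c\,v\,H
\end{equation}
for any increasing sets $Y_t$.

Cut the range of $t$ into $2^{j-k}$ intervals of equal length, with endpoints $t_0<t_1<\cdots$. Let $Z_i(x)$ be the union of the cubes of $\Dy_j$ contained in $x+B_{t_i}$. Let $c(y)$ be the center of the cube of $\Dy_j$ containing $y$. Since $\E_jh=0$, for $t$ in the $i$-th interval we have
\begin{align*}
R_{k,t}h(x)&=\int_{Z_i(x)}\big(\kappa_k(x-y)-\kappa_k(x-c(y))\big)h(y)\,dy\\
&\qquad+\int_{(x+B_t)\setminus Z_i(x)}\kappa_k(x-y)h(y)\,dy .
\end{align*}
The sets $Z_i(x)$ increase with $i$. So \eqref{eq:shell} applies to the first term over the whole range of $t$, with $c\lesssim2^{kd}2^{k-j}$ and $v\lesssim2^{-kd}$. It gives $\J\lesssim2^{k-j}H$.

On the $i$-th interval, the second term involves only points $y$ with $t_i-\sqrt d\,2^{-j}\le|x-y|\le t_{i+1}$. There \eqref{eq:shell} applies with $c\lesssim2^{kd}$ and $v\lesssim2^{-kd}2^{k-j}$, and again gives $\J\lesssim2^{k-j}H$. Joining the $2^{j-k}$ intervals by Lemma \ref{lem:basic}(c), we get $\J\lesssim2^{(k-j)/2}H$.

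(b) Now $\E_kh=h$. Apply \eqref{eq:int} on $|x-y|\le2^{-k}$, with
\[
U=|\kappa_k(x-y)|^{1/2}\big(h(y)-h(x)\big)
\]
and the corresponding scalar $V$. The second factor in \eqref{eq:int} is $\lesssim1$. The function $U$ vanishes unless $x$ and $y$ both lie within $2^{-k}$ of the boundaries of their cubes in $\Dy_j$. So the first factor is $\lesssim2^{j-k}\|h\|_2^2$.

In both parts, the $L_2$ bounds follow from the remark after \eqref{eq:int}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:C}}
Let $K_l(z)=K(z)1_{I_l}(|z|)$. Let $\chi$ be a smooth function that equals $0$ on $B_{1/4}$ and $1$ outside $B_{1/2}$. Take $\kappa_k=K\chi(2^k\cdot)$ for the singular integral, and $\kappa_k=|B_{2^{-k}}|^{-1}$ for the averages. For $t\in I_k$, the cancellation of $K$ gives the first of the identities
\begin{equation}\label{eq:split}
T_tf=\sum_{l<k}K_l*f+R_{k,2^{-k}}f-R_{k,t}f,\qquad M_tf=f_k+(2^kt)^{-d}R_{k,t}f .
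\end{equation}
By Lemma \ref{lem:basic}, it suffices to estimate three paths:
\[
(f_k)_{k\in\Z},\qquad Lf=\Big(\sum_{l<k}K_l*f\Big)_{k\in\Z},\qquad Rf,
\]
where $Rf$ is obtained by joining the paths $R_kf$, $k\in\Z$.

\emph{The $L_2$ estimate.} The first path is covered by \eqref{eq:mart}. Lemma \ref{lem:short} gives
\[
\J(R_k\,df_{k+n})\lesssim2^{-|n|/2}\|df_{k+n}\|_2\qquad(n\in\Z).
\]
For $n\ge1$ this is part (a) with $j=k+n-1$, $u_1=df_{k+n}$, $v_1=1$ and $u_2=v_2=0$. For $n\le0$ it is part (b). For fixed $n$, join these paths over $k$, and then sum over $n$. This gives $\J(Rf)\lesssim\|f\|_2$.

Next, $K_l*h=R_{l,2^{-l}}h-R_{l,2^{-l-1}}h$. So Lemma \ref{lem:short} shows that $\|K_l\D_j\|_{L_2\to L_2}\lesssim2^{-|j-l|/2}$, where $K_l$ also denotes the convolution operator. The same applies to the adjoint of $K_l$. Hence
\[
\|\D_{l+m}K_l\D_{l+n}\|_{L_2\to L_2}\lesssim2^{-(|m|+|n|)/4}.
\]
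For fixed $m$ and $n$, the sums $\sum_{l<k}\D_{l+m}K_l\D_{l+n}f$ form a martingale in $k$. Its $L_2$ norm is $\lesssim2^{-(|m|+|n|)/4}\|f\|_2$. Apply \eqref{eq:mart} and sum over $m$ and $n$. We get $\J(Lf)\lesssim\|f\|_2$, which completes the proof of (J2).

\emph{The weak type estimate.} By Remark \ref{rem:dense}, we may take $f$ to be a finite sum of terms $1_Q\otimes a_Q$, with $Q$ dyadic and $0\le a_Q\in L_1(\M)\cap\M$. Then $f_k\le\lambda$ for all very negative $k$, and we start Cuculescu's construction at such a generation. Only finitely many $p_j$ are nonzero. Write $p_j=\sum_{Q\in\Dy_j}1_Q\otimes p_Q$.

We use the decomposition of \cite{CCP}, namely $f=g+b$ with
\[
g=qfq+\sum_jp_jf_jp_j,\qquad b=\sum_j\big(p_j(f-f_j)q_{j-1}+q_j(f-f_j)p_j\big).
\]
Since $q_{j-1}f_jq_{j-1}\le2^d\lambda$, we have $0\le g\le2^d\lambda$ and $\|g\|_2^2\le2^d\lambda\|f\|_1$. So $g$ is handled by (J2).

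Up to adjoints, $b$ is the sum of two series $\sum_jh_j$, where $h_j=p_j(f-f_j)e_j$ and $e_j$ is $q_{j-1}$ or $q_j$. Taking adjoints only conjugates the kernels, so we may assume that $b=\sum_jh_j$. We have $\E_jh_j=0$ and
\[
h_j=(p_jf^{1/2})(f^{1/2}e_j)-(p_jf_j^{1/2})(f_j^{1/2}e_j).
\]
After rescaling the factors, this reads $h_j=u_1v_1+u_2v_2$, where
\begin{equation}\label{eq:atom}
\E_j(v_i^*v_i)\le1,\qquad u_i=p_ju_i,\qquad\|1_Qu_i\|_2^2=2^d\lambda\,\tau(1_Qp_jf)\quad(Q\in\Dy_j).
\end{equation}
Put
\[
\zeta=1-\bigvee_Q1_{3Q}\otimes p_Q .
\]
Then $\tau(1-\zeta)\le3^d\|f\|_1/\lambda$. Moreover, for almost every $x$ and $y$, we have $\zeta(x)h_j(y)=0$ whenever $|x-y|\le2^{-j}$ or $x,y$ lie in the same cube of $\Dy_j$. Consequently
\[
\zeta\,\E_kh_j=0,\qquad\zeta\,R_{k,t}h_j=0,\qquad\zeta\,(K_k*h_j)=0\qquad\text{for }k\ge j .
\]
Also $\E_kh_j=0$ for $k\le j$. So the martingale of $b$ vanishes after compression by $\zeta$.

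For $n\ge1$, Lemma \ref{lem:short}(a) and \eqref{eq:atom} give
\[
\sum_k\J(R_kh_{k+n})^2\lesssim2^{-n}\lambda\sum_k\tau(p_{k+n}f)\le2^{-n}\lambda\|f\|_1 .
\]
Joining over $k$ and summing over $n$, we get $\J(\zeta\,Rb\,\zeta)^2\lesssim\lambda\|f\|_1$.

It remains to treat $Lb$. For this we follow the Cauchy--Schwarz argument of \cite{CCP}. Let $Q\in\Dy_j$ have center $c_Q$, and let $\omega$ be a bounded scalar function. The integral $\int_Q\omega h_j$ has left support under $p_Q$. Using \eqref{eq:atom} and the inequality $\lambda|Q|\nu(p_Q)\le\tau(1_Qp_jf)$, we find
\[
\Big\|\int_Q\omega h_j\Big\|_{L_1(\M)}\le\nu(p_Q)^{1/2}\,\sup_Q|\omega|\,\sum_i\|1_Qu_i\|_2\,|Q|^{1/2}\lesssim\sup_Q|\omega|\;\tau(1_Qp_jf).
\]
For $l<j$ we have
\[
\int\sup_{y\in Q}\big|K_l(x-y)-K_l(x-c_Q)\big|\,dx\lesssim2^{l-j}.
\]
Here we use the gradient bound away from the two boundary spheres of $K_l$, and the size bound within distance $\sqrt d\,2^{-j}$ of them. Since $h_j$ has mean zero on each $Q\in\Dy_j$, it follows that $\|K_l*h_j\|_1\lesssim2^{l-j}\tau(p_jf)$. Thus
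\[
\Var(\zeta\,Lb\,\zeta)\le\sum_j\sum_{l<j}\|K_l*h_j\|_1\lesssim\|f\|_1 .
\]
Let $e'$ be the projection that Lemma \ref{lem:var}(a) assigns to this path. Then (J1) holds with $e=\zeta\wedge e'$. \qed

\subsection*{Proof of Corollary \ref{cor:D}}
We use Calder\'on's transference. For $N>0$ let $F(x)=1_{B_{2N}}(x)\,\alpha_x(f)$. Then $M_tF(x)=\alpha_x(A_tf)$ for $|x|\le N$ and $t\le N$. Suppose that $z$ is a $\delta$-approximant for $(M_tF)$. The average of $\alpha_{-x}(z_t(x))$ over $x\in B_N$ is then a $\delta$-approximant for $(A_tf)_{t\le N}$. It follows that
\[
\TV_\delta\big((A_tf)_{t\le N}\big)\le|B_N|^{-1}\,\TV_\delta\big((M_tF)_t\big)\lesssim\delta^{-1}\|f\|_2^2 .
\]
Lemma \ref{lem:basic}(a) removes the restriction $t\le N$. This proves (J2).

For \eqref{eq:weakV} we may assume that $f\in L_1(\M)\cap\M$. Theorem \ref{thm:C} and Lemma \ref{lem:var}(b), applied to $F$, give a projection-valued function $e(x)$. For almost every $x$, the bound $\V_\rho(e(x)M_tF(x)e(x))\lesssim\lambda$ holds along rational radii. Choose such an $x\in B_N$ with $\nu(1-e(x))\lesssim\|f\|_1/\lambda$, and apply $\alpha_{-x}$. By weak-$*$ continuity in $t$, this proves \eqref{eq:weakV} for the radii $t\le N$, with constants independent of $N$.

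It remains to treat $t\ge N$ for one large $N$. Let $f_\infty$ be the $L_2$ limit of $A_Sf$ as $S\to\infty$. It is invariant, and $\|f_\infty\|_1\le\|f\|_1$. Choose $S$ with $\|A_Sf-f_\infty\|_2^2\le\lambda\|f\|_1$, and write
\[
f=f_\infty+(A_Sf-f_\infty)+h,\qquad h=f-A_Sf .
\]
The first term gives a constant path, which is handled by Chebyshev's inequality. The second is handled by (J2) and Lemma \ref{lem:var}(b). For the third, note that $\|A_th\|_\infty\lesssim(S/t)\|f\|_\infty$. Moreover, $t^dA_t$ is increasing on positive operators, so on each interval $[2^i,2^{i+1}]$ we have $\V_1(A_th)\lesssim\|f\|_\infty$. By (N3), on that interval
\[
\V_\rho(A_th)\lesssim(2^{-i}S)^{1-1/\rho}\|f\|_\infty .
\]
These bounds are summable in $i$. So $\V_\rho((A_th)_{t\ge N})\le\lambda$ for $N$ large. Intersecting the projections completes the proof. \qed

\begin{remark}
Let $1<p<2$ and split $f\in L_p$ at height $\lambda$. Applying (J1) to the large part and (J2) to the small part gives \eqref{eq:weakV} with $\tau(1-e)\lesssim\lambda^{-p}\|f\|_p^p$. So in all the results above, the weak type $(p,p)$ variation inequality holds for $1\le p\le2$ and every $\rho>2$.

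The jump inequalities also give convergence directly. If $\J((x_n))<\infty$, then for each $\delta$ the sequence is within distance $\delta$ of a linear combination of four increasing $L_1$-bounded sequences. Such sequences converge bilaterally almost uniformly, and hence so does $(x_n)$.
\end{remark}

\begin{remark}
Some questions are left open. We do not decide the borderline case $\rho=p'>2$ of Theorem \ref{thm:A}(b). For Theorem \ref{thm:C} and Corollary \ref{cor:D} we prove no strong estimates in $L_p(\A;\V_\rho)$. Finally, Theorem \ref{thm:B} does not cover the non-cancellative Haar systems that are also allowed in \cite{CL}.
\end{remark}

\end{document}
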